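\documentclass[11pt]{article}

\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}[theorem]

\DeclareMathOperator{\atw}{\alpha\mbox{-}\mathsf{tw}}
\DeclareMathOperator{\tw}{\mathsf{tw}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\title{Excluding a Planar Graph as an Induced Minor\\ in Graphs Without Induced Stars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A graph is $K_{1,d}$-free if no vertex has $d$ pairwise non-adjacent neighbors.
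We prove that for all $k$ and $d$, the $K_{1,d}$-free graphs that exclude the $(k\times k)$-grid as an induced minor have bounded tree-independence number.
This confirms a conjecture of Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel, and Wiederrecht.
For fixed $d$, our bound is that of the ordinary Grid Theorem up to a factor polylogarithmic in $k$.

The main step is an induced version of Menger's Theorem, conjectured by Choi and Wiederrecht, which we obtain with a linear bound:
between any two vertex sets of a $K_{1,d}$-free graph there are $k$ pairwise non-adjacent paths, or there is a separator of independence number $\mathcal{O}_d(k)$.
Both results rest on the fact that the edges of a $K_{1,d}$-free graph can be covered by vertex sets of bounded independence number, with every vertex in a bounded number of the sets.
\end{abstract}

\section{Introduction}\label{sec:intro}

Robertson and Seymour's Grid Theorem \cite{RS5} identifies grids as the only obstruction to small treewidth.
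For a positive integer $k$, let $g(k)$ be the least integer such that every graph of treewidth at least $g(k)$ has the $(k\times k)$-grid as a minor.
The theorem says that $g(k)$ exists, and Chuzhoy and Tan \cite{CT} showed that $g(k)\in\mathcal{O}(k^9\operatorname{polylog}k)$; see \cite{Haj} for recent work on the exponent.

The picture changes when edges may not be deleted.
A graph $H$ is an \emph{induced minor} of $G$ if it arises from an induced subgraph of $G$ by contracting edges.
Complete graphs have large treewidth and no induced minors other than complete graphs, so an induced Grid Theorem needs an additional hypothesis or a different width parameter.
Korhonen showed that bounded degree is a sufficient hypothesis.

\begin{theorem}[\cite{Kor}]\label{thm:korhonen}
There is a function $f(k,\Delta)\in\mathcal{O}(k^{10}+2^{\Delta^5})$ such that every graph with maximum degree at most $\Delta$ and treewidth at least $f(k,\Delta)$ has the $(k\times k)$-grid as an induced minor.
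\end{theorem}

The induced counterpart of bounded degree is being \emph{$K_{1,d}$-free}, that is, having no induced subgraph isomorphic to the star $K_{1,d}$.
This permits large cliques, and the matching counterpart of treewidth is the \emph{tree-independence number} $\atw$, introduced by Yolov \cite{Yol} and by Dallard, Milani\v{c}, and \v{S}torgel \cite{DMS}, in which a bag is measured by its independence number.
Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel, and Wiederrecht proposed that Theorem~\ref{thm:korhonen} survives both replacements.

\begin{conjecture}[\cite{DKK}]\label{conj:grid}
For all $k$ and $d$, the class of $K_{1,d}$-free graphs without the $(k\times k)$-grid as an induced minor has bounded tree-independence number.
\end{conjecture}

Since every planar graph is an induced minor of a grid, the conjecture can be approached one planar graph at a time.
It was verified for disjoint unions of cycles \cite{AGHK} and for wheels \cite{CHMW}.
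Choi and Wiederrecht \cite{CW} proved it for ladders, also when every rung is subdivided once, and Hickingbotham and Joret \cite{HJ} proved it for apex-forests.
Further special cases appear in \cite{BCKV,GHW}.
For arbitrary planar graphs, Chudnovsky, Czy\.{z}ewska, Pilipczuk, and Rz\k{a}\.{z}ewski \cite{CCPR} obtained a bound that is polylogarithmic in the number of vertices of the host graph.

\subsection{Our results}

We prove Conjecture~\ref{conj:grid} in full.

\begin{theorem}\label{thm:main}
For every $d\geq 2$ there is a constant $c$ such that for every positive integer $k$ and every $K_{1,d}$-free graph $G$, either
\begin{enumerate}
    \item $G$ has the $(k\times k)$-grid as an induced minor, or
    \item $\atw(G)\leq g(k+2)\log^{c}(k+2)$.
\end{enumerate}
\end{theorem}

In particular, the bound is in $\mathcal{O}_d(k^{10})$, and it improves whenever the bound on $g$ does.
Its dependence on $k$ is nearly optimal: for $d\geq 4$ no bound below $g(k)/\operatorname{polylog}k$ is possible (Observation~\ref{obs:lower}).

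Theorem~\ref{thm:main} follows from a statement about induced subgraphs.
It says that in a $K_{1,d}$-free graph, almost all of the tree-independence number is witnessed by a subcubic induced subgraph.

\begin{theorem}\label{thm:subcubic}
For every $d\geq 2$ there are constants $c$ and $w_0$ such that every $K_{1,d}$-free graph $G$ with $\atw(G)\geq w\geq w_0$ has an induced subgraph of maximum degree at most $3$ and treewidth at least $w/\log^c w$.
\end{theorem}

Among the consequences are the independence Erd\H{o}s-P\'osa property of all connected planar graphs in $K_{1,d}$-free graphs, and a polynomial-time algorithm for \textsc{Maximum Weight Independent Set} on $K_{1,d}$-free graphs excluding a planar induced minor.

\subsection{Non-adjacent paths between two vertex sets}

Choi and Wiederrecht \cite{CW} identified the lack of a Menger-type theorem as the main obstacle to Conjecture~\ref{conj:grid}, and conjectured one for $K_{1,d}$-free graphs.
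Hickingbotham and Joret \cite{HJ} showed that such a theorem would imply Conjecture~\ref{conj:grid}, and proved a version of it for $K_{1,d}$-free graphs excluding an apex-forest as an induced minor.
It was also known for graphs of bounded degree \cite{GKL,HNST}, and for graphs whose maximal cliques interact in a restricted way \cite{GHW}.
We prove the conjecture of Choi and Wiederrecht, with the optimal order of growth in $k$.

\begin{theorem}\label{thm:menger}
For every $d\geq 2$ there is a positive integer $\mu$ such that for every positive integer $k$, every $K_{1,d}$-free graph $G$, and all $A,B\subseteq V(G)$, there exists either
\begin{enumerate}
    \item a collection of $k$ pairwise non-adjacent $A$-$B$ paths, or
    \item a separator $S$ between $A$ and $B$ with $\alpha(S)<\mu k$.
\end{enumerate}
\end{theorem}

For comparison, if paths are required to be at distance at least $3$, then in general graphs both the coarse Menger conjecture in its weak form \cite{NSS} and the coarse grid conjecture \cite{AD} fail.

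The proof of Theorem~\ref{thm:menger} has two new ingredients.
The first is structural.
By a theorem of Krausz \cite{Kra}, the edges of a line graph can be covered by cliques so that each vertex is in at most two of them.
We show that every $K_{1,d}$-free graph has a similar cover, in which the cliques are replaced by sets of bounded independence number and two is replaced by a constant (Theorem~\ref{thm:cover}).

The second is a rounding procedure.
If there is no separator of small independence number, then linear programming duality provides a large fractional flow from $A$ to $B$ which puts at most one unit on each set of the cover.
Sampling paths from this flow at random would leave a congestion that depends on $|V(G)|$.
We use iterated rounding in the spirit of Beck and Fiala \cite{BF} instead, and exploit that a set of bounded independence number which is visited by many paths offers many opportunities to reroute them.
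This moves a flow of the same value into an induced subgraph of bounded degree, where the result of \cite{GKL,HNST} applies.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the known results we use.
We construct the cover in Section~\ref{sec:cover} and round flows in Section~\ref{sec:round}.
These are combined in Section~\ref{sec:menger} to prove Theorem~\ref{thm:menger}.
Section~\ref{sec:grid} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:subcubic}, and Section~\ref{sec:apps} their consequences.
Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple unless stated otherwise, logarithms are binary, and $[n]=\{1,\dots,n\}$.
The closed neighborhood of a vertex $v$ is $N[v]$.
For $X\subseteq V(G)$, we write $\alpha(X)$ for the independence number of $G[X]$, and call $X$ \emph{connected} if it is non-empty and $G[X]$ is connected.
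If $d\geq 2$ and $G$ is $K_{1,d}$-free, then
\begin{equation}\label{eq:star}
\alpha(N[v])\leq d-1\qquad\text{for every }v\in V(G).
\end{equation}

Two vertex sets \emph{touch} if they intersect or some edge joins them.
Two subgraphs are \emph{non-adjacent} if their vertex sets do not touch.
An \emph{$A$-$B$ path} is a path, possibly of length $0$, with its first vertex in $A$ and its last vertex in $B$.
A \emph{separator} between $A$ and $B$ is a vertex set that meets every $A$-$B$ path; it may intersect $A\cup B$.
A \emph{separation} of $G$ is a partition $(V_1,S,V_2)$ of $V(G)$, with empty parts allowed, such that no edge joins $V_1$ to $V_2$.

An \emph{$A$-$B$ flow} $y$ assigns a non-negative weight to each $A$-$B$ path, and its \emph{value} is the total weight.
We write $y(v)$ for the total weight of the paths that contain $v$, and $y(X)\coloneqq\sum_{v\in X}y(v)$.

The induced Menger theorem for bounded degree is due to Gartland, Korhonen, and Lokshtanov and, independently, to Hendrey, Norin, Steiner, and Turcotte.

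\begin{theorem}[\cite{GKL,HNST}]\label{thm:bddmenger}
For every $\Delta$ there is a positive integer $c_\Delta$ such that for every $k$, every graph $G$ of maximum degree at most $\Delta$, and all $A,B\subseteq V(G)$, there are $k$ pairwise non-adjacent $A$-$B$ paths or there is a separator between $A$ and $B$ of size at most $c_\Delta k$.
\end{theorem}

\subsection{Treewidth and tree-independence number}

A \emph{tree-decomposition} of $G$ assigns a \emph{bag} $\beta(x)\subseteq V(G)$ to each node $x$ of a tree, so that both ends of each edge share a bag, and the nodes whose bags contain a given vertex form a non-empty subtree.
The \emph{treewidth} $\tw(G)$ is the minimum of $\max_x|\beta(x)|-1$ over all tree-decompositions, and $\atw(G)$ is the minimum of $\max_x\alpha(\beta(x))$.
We use the standard fact \cite{RS2} that for every $I\subseteq V(G)$ there is a separation $(V_1,S,V_2)$ with $|S|\leq\tw(G)+1$ and $|I\cap V_j|\leq 2|I|/3$ for $j\in[2]$.
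We also need the treewidth sparsifiers of Chekuri and Chuzhoy.

\begin{theorem}[\cite{CC}]\label{thm:cc}
There is a constant $\delta$ such that for all sufficiently large $w$, every graph of treewidth at least $w$ has a subgraph of maximum degree at most $3$ and treewidth at least $w/\log^\delta w$.
\end{theorem}

Following Korhonen \cite{Kor}, a graph is \emph{sparsifiable} if it has maximum degree at most $3$, and for each vertex $v$ of degree $3$, either all neighbors of $v$ have degree at most $2$, or one neighbor has degree at most $2$ and the other two are adjacent.

\begin{theorem}[\cite{Kor}]\label{thm:sparsifiable}
The following statements hold.
\begin{enumerate}
    \item For every $\Delta$ there is a constant $c$ such that for all sufficiently large $w$, every graph of maximum degree at most $\Delta$ and treewidth at least $w$ has a sparsifiable induced subgraph of treewidth at least $w/\log^c w$.
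    \item A sparsifiable graph with the $((k+2)\times(k+2))$-grid as a minor has the $(k\times k)$-grid as an induced minor.
\end{enumerate}
\end{theorem}

In the numbering of the arXiv version of \cite{Kor}, the first statement is Lemma~3 applied $\Delta^4+1$ times, as in the proof of Lemma~4.
The second is the remark following Lemma~2.

\section{Covering a graph without induced stars}\label{sec:cover}

\begin{definition}
An \emph{$r$-family} in a graph $G$ is a family $\cX$ of subsets of $V(G)$ such that $\alpha(X)\leq r$ for all $X\in\cX$, and every vertex lies in at least one and at most $r$ members of $\cX$.
It is an \emph{$r$-cover} if, in addition, every edge has both ends in a common member.
\end{definition}

A graph with an $r$-cover is $K_{1,r^2+1}$-free, because each closed neighborhood is contained in the union of at most $r$ members.
In this section we prove the converse.

\begin{theorem}\label{thm:cover}
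For every $d\geq 2$ there is a positive integer $r$ such that every $K_{1,d}$-free graph has an $r$-cover.
\end{theorem}

We cover the neighborhoods of $G$ in $d$ rounds, and measure our progress with the following objects.
For $t\geq 0$, a \emph{$t$-comb of size $m$} is a sequence $(x_1,J_1),\dots,(x_m,J_m)$ such that
\begin{itemize}
    \item $x_i\in V(G)$, $J_i\subseteq N[x_i]$, and $|J_i|=t$ for each $i\in[m]$, and
    \item the sets $J_1,\dots,J_m$ are pairwise disjoint and their union is independent.
\end{itemize}
The vertices $x_i$ are the \emph{roots} of the comb, and need not be distinct.
The comb is \emph{rooted in} a set $R$ if all its roots lie in $R$.
It is \emph{scattered} for a family of vertex sets if no member of the family contains both $x_i$ and $x_j$ for distinct indices $i,j$.
If the family covers $V(G)$, then the roots of a scattered comb are distinct.
The next observation is immediate from \eqref{eq:star}.

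\begin{observation}\label{obs:comb}
Let $(x_i,J_i)_{i\in[m]}$ be a $t$-comb in a $K_{1,d}$-free graph $G$ and let $W\subseteq V(G)$.
Then $J_i$ touches $W$ for at most $(d-1)|W|$ indices $i$.
\end{observation}

\begin{lemma}\label{lem:comb}
For all integers $d\geq 2$ and $0\leq t\leq d$ there is a positive integer $c$ with the following property.
Every $K_{1,d}$-free graph has a $c$-family $\cX$ and, for each vertex $u$, a list $\cL(u)\subseteq\cX$ with $|\cL(u)|\leq c$, such that no $t$-comb of size $c$ is rooted in
\[R(u)\coloneqq N[u]\setminus\bigcup\cL(u).\]
\end{lemma}

\begin{proof}
We use downward induction on $t$.
By \eqref{eq:star} there is no $d$-comb of size $1$, so for $t=d$ we may take $c=1$, the family of all singletons, and empty lists.

Now let $t<d$, and let $c$, $\cX$, $\cL$, and $R$ satisfy the statement for $t+1$.
Put $\tau\coloneqq cd^2$ and $m\coloneqq c\tau$.
We construct sets $Y_1,Y_2,\dots$ one at a time.
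Suppose that $Y_1,\dots,Y_{j-1}$ are given.
If there is a $t$-comb of size $m$ that is scattered for $\cX\cup\{Y_1,\dots,Y_{j-1}\}$ and whose roots form a clique, then we choose one, let $K_j$ be its set of roots, and define
\[Y_j\coloneqq\{u\in V(G) : |N[u]\cap K_j|\geq\tau\}.\]
Otherwise we stop.
As $K_j\subseteq Y_j$ and $m\geq 2$, no clique is chosen twice, so the process ends.
By \eqref{eq:star}, each vertex of $K_j$ lies in the closed neighborhoods of at most $d-1$ vertices of any independent set.
Hence $\alpha(Y_j)\leq(d-1)m/\tau<cd$.

\begin{claim}\label{clm:ply}
Every vertex lies in fewer than $c$ of the sets $Y_j$.
\end{claim}

Suppose that $u$ lies in $c$ of them.
We rename these sets as $Y_1,\dots,Y_c$, keeping their order, and rename their cliques accordingly.
First, for $j=c,c-1,\dots,1$, we choose
\[y_j\in K_j\setminus\Big(\bigcup_{i<j}Y_i\cup\bigcup_{l>j}N[y_l]\Big).\]
For $i<j$, the set $Y_i$ contains at most one vertex of $K_j$, by the choice of $K_j$.
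For $l>j$, we have $y_l\notin Y_j$, so $N[y_l]$ contains fewer than $\tau$ vertices of $K_j$.
Thus at most $(c-1)\tau<m$ vertices of $K_j$ are excluded, and the choice is possible.
The vertices $y_1,\dots,y_c$ are distinct and pairwise non-adjacent.

Next, for $j=1,\dots,c$, we choose a pair $(x_j,J_j)$ from the comb that defines $K_j$, such that $x_j\in R(u)$ and $J_j$ does not touch
\[W\coloneqq\{y_1,\dots,y_c\}\cup J_1\cup\dots\cup J_{j-1}.\]
Each member of $\cL(u)$ contains at most one vertex of $K_j$, and $u\in Y_j$, so $|R(u)\cap K_j|\geq\tau-c=c(d^2-1)$.
Since $|W|\leq cd$, Observation~\ref{obs:comb} excludes at most $cd(d-1)<c(d^2-1)$ pairs, and this choice is possible as well.

As $K_j$ is a clique, we have $y_j\in N[x_j]$.
Therefore $(x_j,J_j\cup\{y_j\})_{j\in[c]}$ is a $(t+1)$-comb of size $c$ rooted in $R(u)$, a contradiction.
This proves the claim.
\medskip

Let $\cX'$ consist of $\cX$ and all the sets $Y_j$.
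By Claim~\ref{clm:ply}, each vertex lies in fewer than $2c$ members of $\cX'$.
By Ramsey's Theorem there is an integer $M$ such that every graph on $M$ vertices has a clique of size $m$ or an independent set of size $d$.

Fix a vertex $u$.
Every $t$-comb that is rooted in $N[u]$ and scattered for $\cX'$ has size less than $M$, since otherwise $m$ of its roots would form a clique and the process above would not have stopped.
Choose such a comb $\mathcal{C}$ of maximum size, and let $\cL'(u)$ be the set of all members of $\cX'$ that contain a root of $\mathcal{C}$.
Then $|\cL'(u)|\leq 2cM$.

Let $W$ be the union of the sets $J$ over all pairs $(x,J)$ of $\mathcal{C}$, so $|W|\leq tM$.
Suppose that some $t$-comb of size $d^2M$ is rooted in $N[u]\setminus\bigcup\cL'(u)$.
By Observation~\ref{obs:comb}, it has a pair $(x,J)$ such that $J$ does not touch $W$.
Appending $(x,J)$ to $\mathcal{C}$ gives a larger $t$-comb that is rooted in $N[u]$ and scattered for $\cX'$, a contradiction.
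Hence $\cX'$ and $\cL'$ satisfy the statement for $t$ with the constant $2cd^2M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Apply Lemma~\ref{lem:comb} with $t=0$.
A $0$-comb is just a sequence of vertices, with repetitions allowed, so $R(u)$ is empty for every $u$.
In other words, $N[u]\subseteq\bigcup\cL(u)$.
For each unordered pair of members $X,X'\in\cX$, possibly equal, let
\[Z_{X,X'}\coloneqq\{u\in X: X'\in\cL(u)\}\cup\{u\in X' : X\in\cL(u)\}.\]
Each of these sets has independence number at most $2c$, and each vertex lies in at most $c^2$ of them.
If $u$ and $v$ are equal or adjacent, then there are $X\in\cL(v)$ with $u\in X$ and $X'\in\cL(u)$ with $v\in X'$, and so $u,v\in Z_{X,X'}$.
Thus the sets $Z_{X,X'}$ form a $2c^2$-cover.
\end{proof}

\section{Rounding a flow}\label{sec:round}

We now show that a flow which is light on every member of an $r$-family can be moved onto a set that meets every member in a bounded number of vertices.

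\begin{theorem}\label{thm:round}
For every positive integer $r$ there are positive integers $C$ and $D$ with the following property.
Let $\cX$ be an $r$-family in a graph $G$, let $A,B\subseteq V(G)$, and let $\kappa$ be a positive integer.
Suppose that there is an $A$-$B$ flow $y$ of value $\kappa$ with $y(X)\leq 1$ for all $X\in\cX$.
Then there is a set $U\subseteq V(G)$ such that $|X\cap U|\leq D$ for all $X\in\cX$, and $G[U]$ contains at least $\kappa/C$ pairwise disjoint $A$-$B$ paths.
\end{theorem}

Here is an outline of the proof.
We keep one linear constraint for each member of $\cX$, and drop it once the flow uses only few vertices of that member.
As long as some constraint remains, we want the flow to have more degrees of freedom than there are constraints.
This would hold if the paths could be reconnected freely inside each member, as they can inside a clique.
To simulate cliques, we route the flow through small connected sets, called blocks, and not through single vertices.
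When two paths meet inside a member and cannot exchange their continuations, their blocks are merged.
This doubles a lower bound on the independence number of the block, so it can be repeated only a bounded number of times.
Geometric weights pay for these merges, and for dissolving the blocks of a member when its constraint is dropped.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Put
\[\lambda\coloneqq 2r^3,\qquad C\coloneqq 2\lambda^r,\qquad D\coloneqq r^3(C+2r^2+2).\]

\paragraph{The network.}
Consider a subfamily $\cH\subseteq\cX$ and a set $U\subseteq V(G)$.
Let $h(v)$ be the number of members of $\cH$ that contain the vertex $v$, and call $v$ \emph{free} if $h(v)=0$.
For $X\in\cH$ and an integer $i\geq 0$, a \emph{block of type $(X,i)$} is a connected set $S\subseteq X\cap U$ with
\[|S|\leq 4^i\qquad\text{and}\qquad\alpha(S)\geq 2^i.\]
Blocks of different types are regarded as different, even if they have the same vertices, and we write $i(S)\coloneqq i$.
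As $\alpha(X)\leq r$, we have $2^i\leq r$.
Hence $|S|\leq r^2$, at most $r|\cH|$ types occur, and
\begin{equation}\label{eq:weight}
\lambda^{h(v)}8^{-i(S)}\geq 2\lambda^{h(v)-1}\geq 2\qquad\text{for all }v\in S.
\end{equation}
In addition, each free vertex $v\in U$ forms a \emph{free block} $\{v\}$, which has no type.

The \emph{network} of $(\cH,U)$ is the digraph with a source $s$, a sink $t$, two nodes $S^-$ and $S^+$ for each block $S$, and the following arcs.
\begin{itemize}
    \item An \emph{inner arc} $S^-T^+$ whenever $S$ and $T$ are blocks of the same type that touch, including the case $S=T$.
    \item A \emph{free arc} $S^-S^+$ for each free block $S$.
    \item An \emph{outer arc} $S^+T^-$ whenever $S$ and $T$ are any blocks that touch, including the case $S=T$; an outer arc $sS^-$ whenever $S$ meets $A$; and an outer arc $S^+t$ whenever $S$ meets $B$.
\end{itemize}
Let $f$ be a non-negative $s$-$t$ flow in the network, and write $f(S^-)$ and $f(S^+)$ for the amounts that pass through the two nodes of $S$.
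The \emph{load} of a non-free vertex $v$ and the load of a member $X\in\cH$ are
\[L_f(v)\coloneqq\lambda^{h(v)}\sum_{S\ni v}8^{-i(S)}\big(f(S^-)+f(S^+)\big)\qquad\text{and}\qquad L_f(X)\coloneqq\sum_{v\in X}L_f(v),\]
where the first sum is over all blocks containing $v$.
Loads are linear functions of $f$.
We call $f$ \emph{feasible} if it has value $\kappa$, it is at most $C$ on each free arc, and $L_f(X)\leq C$ for all $X\in\cH$.
We call $(\cH,U)$ \emph{good} if its network has a feasible flow and $|X\cap U|\leq D$ for all $X\in\cX\setminus\cH$.

The pair $(\cX,V(G))$ is good.
Indeed, in each path of $y$, represent each vertex $v$ by the inner arc $\{v\}^-\{v\}^+$ of some type $(X,0)$ with $v\in X$.
The resulting flow satisfies $L_f(v)\leq 2\lambda^ry(v)$, so it is feasible.

Choose a good pair $(\cH,U)$ that minimizes $|\cH|+|U|$.
If $\cH=\emptyset$, then all blocks are free, and a feasible flow shows that every separator between $A\cap U$ and $B\cap U$ in $G[U]$ has at least $\kappa/C$ vertices.
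In this case $U$ is as desired by Menger's Theorem.
So we assume that $\cH\neq\emptyset$ and derive a contradiction.

\begin{claim}\label{clm:large}
Every $X\in\cH$ satisfies $|X\cap U|>D$.
\end{claim}

Suppose that $|X\cap U|\leq D$.
We show that $(\cH\setminus\{X\},U)$ is good, contrary to minimality.
Take a feasible flow $f$ for $(\cH,U)$, decompose it into weighted $s$-$t$ paths and cycles, and discard the cycles.

In each path, we replace the inner arcs of the types $(X,i)$ one at a time.
Let $S^-T^+$ be such an arc.
Some vertex $a\in S$ touches the preceding block, or lies in $A$ if there is no preceding block.
Likewise, some vertex $b\in T$ touches the following block or lies in $B$.
Choose a path from $a$ to $b$ in the connected graph $G[S\cup T]$.
We replace $S^-T^+$ by the arcs $\{v\}^-\{v\}^+$ for the vertices $v$ of this path, in order, and join consecutive blocks by outer arcs.
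Here $\{v\}$ has type $(X',0)$ for some $X'\in\cH\setminus\{X\}$ containing $v$, and is a free block if there is no such $X'$.
In the end we have weighted $s$-$t$ walks in the network of $(\cH\setminus\{X\},U)$, which form a flow of value $\kappa$.

Only vertices $v\in X$ receive new arcs, and for these $h(v)$ drops by one.
Consider a replaced arc in a path of weight $\varepsilon$.
By \eqref{eq:weight}, it contributed at least $2\varepsilon\lambda^{h(v)-1}$ to the old load of each $v\in S\cup T$, where $h$ refers to $\cH$.
If $v$ remains non-free, then the replacement contributes at most $2\varepsilon\lambda^{h(v)-1}$ to its new load.
The contributions of all other arcs do not increase, so no load increases.
If $v$ becomes free, then its free arc carries at most $L_f(v)\leq L_f(X)\leq C$.
Hence the new flow is feasible.
This proves the claim.

\paragraph{An extremal flow.}
The feasible flows form a non-empty polytope, since by \eqref{eq:weight} at most $C$ units pass through each node other than $s$ and $t$.
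Choose a feasible flow $f$ such that
\begin{enumerate}[(i)]
    \item $\sum_{X\in\cH}L_f(X)$ is minimum,
    \item subject to (i), the sum of $f(e)^2$ over all outer arcs $e$ is maximum, and
    \item subject to (i) and (ii), the number of inner arcs with positive flow is maximum.
\end{enumerate}
A \emph{hub} is a component of the undirected graph formed by the inner arcs with positive flow and their ends.
All nodes of a hub come from blocks of one type, which we call the type of the hub.

\begin{claim}\label{clm:hubs}
There are at most $r$ hubs of each type, and hence at most $r^2|\cH|$ hubs in total.
\end{claim}

Suppose that there are $r+1$ hubs of type $(X,i)$, and choose an inner arc $S_j^-T_j^+$ with positive flow in each of them.
As $\alpha(X)\leq r$, two of the sets $S_j$ touch, say $S_1$ and $S_2$.
Let $\varepsilon>0$ be smaller than both $f(S_1^-T_1^+)$ and $f(S_2^-T_2^+)$.

Assume first that $S_1$ touches $T_2$ and $S_2$ touches $T_1$.
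Then $S_1^-T_2^+$ and $S_2^-T_1^+$ are inner arcs, and they carry no flow because they join distinct hubs.
Add $\varepsilon$ to both of them and subtract $\varepsilon$ from $S_1^-T_1^+$ and $S_2^-T_2^+$.
This changes no load and no outer arc, so it contradicts (iii).

Hence two of the four blocks do not touch.
The set $Q\coloneqq S_1\cup T_1\cup S_2\cup T_2$ is connected, has at most $4^{i+1}$ vertices, and satisfies $\alpha(Q)\geq 2^{i+1}$.
So $Q$ is a block of type $(X,i+1)$.
For $j=1,2$ in turn, move $\varepsilon$ units from $S_j^-T_j^+$ to $Q^-Q^+$, redirect $\varepsilon$ units of the flow entering $S_j^-$ so that they enter $Q^-$, and redirect $\varepsilon$ units of the flow leaving $T_j^+$ so that they leave $Q^+$.
The required outer arcs exist because $S_j\cup T_j\subseteq Q$.
The load of each $v\in Q$ loses at least $\varepsilon\lambda^{h(v)}8^{-i}$ and gains $4\varepsilon\lambda^{h(v)}8^{-i-1}$, so it strictly decreases.
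The loads of the other vertices and the flows on the free arcs are unchanged.
This contradicts (i) and proves the claim.

\paragraph{Counting degrees of freedom.}
Form a directed multigraph $\Gamma$ from the network as follows.
Identify the nodes of each hub, keep only those outer and free arcs on which $f$ is not an integer, and delete isolated vertices.
A loop contributes $2$ to the degree of its vertex.
The net flow out of each hub, and out of each node that is not in a hub, is $0$ or $\pm\kappa$.
These numbers are integers, so $\Gamma$ has no vertex of degree $1$.

By Claim~\ref{clm:large}, the set $U$ has more than $D|\cH|/r$ non-free vertices.
Each such vertex $v$ lies in a block that has a node in a hub, since otherwise $f$ would show that $(\cH,U\setminus\{v\})$ is good.
Blocks have at most $r^2$ vertices, so the hubs contain more than $D|\cH|/r^3$ nodes in total.
By \eqref{eq:weight}, a node of a block of type $(X,i)$ that carries at least one unit of flow contributes at least $1$ to $L_f(X)$.
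Thus there are at most $C|\cH|$ such nodes.
Every other node of a hub is incident with an outer arc whose flow lies strictly between $0$ and $1$.
Consequently, the degrees of the hubs in $\Gamma$ sum to more than $(D/r^3-C)|\cH|=(2r^2+2)|\cH|$.
With Claim~\ref{clm:hubs} we obtain
\[2\big(|E(\Gamma)|-|V(\Gamma)|\big)=\sum_{x\in V(\Gamma)}\big(\deg_\Gamma(x)-2\big)>(2r^2+2)|\cH|-2r^2|\cH|=2|\cH|.\]
Hence the vector space of real-valued circulations on $\Gamma$ has dimension greater than $|\cH|$.

Fix a spanning tree of each hub.
A circulation $\varphi$ on $\Gamma$ sends net flow $0$ into each hub, so it extends uniquely along the arcs of these trees to a real-valued circulation $\widehat\varphi$ on the network.
The map $\varphi\mapsto\widehat\varphi$ is linear, and $\widehat\varphi$ vanishes on every arc on which $f$ vanishes.
By the dimension bound, there is $\varphi\neq 0$ such that adding a multiple of $\widehat\varphi$ to $f$ changes none of the $|\cH|$ loads $L_f(X)$.
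The free arcs of $\Gamma$ carry less than $C$, as $C$ is an integer.
So for small $\varepsilon>0$, both $f+\varepsilon\widehat\varphi$ and $f-\varepsilon\widehat\varphi$ are feasible and satisfy (i).

The free arcs form a matching in $\Gamma$, so $\varphi$ is non-zero on some outer arc.
By strict convexity, one of the two flows has a larger sum of squares on the outer arcs than $f$.
This contradicts (ii) and completes the proof.
\end{proof}

\section{Finding non-adjacent paths}\label{sec:menger}

To apply Theorem~\ref{thm:round} we need a fractional version of Theorem~\ref{thm:menger}.
We cut at a threshold distance from $A$, which is the usual way to round a fractional separator; see \cite{KLSSX} for its use with separators covered by few cliques.
In $K_{1,d}$-free graphs, the greedy argument of the Vitali covering lemma shows that this loses only a constant factor.

\begin{lemma}\label{lem:fractional}
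Let $d\geq 2$, let $\cX$ be an $r$-family in a $K_{1,d}$-free graph $G$, let $A,B\subseteq V(G)$, and let $\kappa>0$.
Then there is an $A$-$B$ flow $y$ of value $\kappa$ with $y(X)\leq 1$ for all $X\in\cX$, or there is a separator $S$ between $A$ and $B$ with $\alpha(S)<3dr\kappa$.
\end{lemma}

\begin{proof}
Suppose that there is no such flow.
By linear programming duality, there are weights $z(X)\geq 0$ with $\sum_{X\in\cX}z(X)<\kappa$ such that, for the vertex lengths $\ell(v)\coloneqq\sum_{X\ni v}z(X)$, every $A$-$B$ path has total length at least $1$.
An independent set meets each $X\in\cX$ in at most $r$ vertices, so its total length is less than $r\kappa$.

We ignore the components of $G$ that are disjoint from $A$.
Let $\rho(v)$ be the least total length of a path from $A$ to $v$, with both ends counted, and let $I_v\coloneqq[\rho(v)-\ell(v),\rho(v)]$.
If $uv$ is an edge, then $\rho(v)-\ell(v)\leq\rho(u)$ and $\rho(u)-\ell(u)\leq\rho(v)$, so $I_u$ and $I_v$ intersect.
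Moreover, $0\in I_a$ for $a\in A$, and $\rho(b)\geq 1$ for $b\in B$.
Hence the intervals along any $A$-$B$ path cover $[0,1]$, and
\[S_\theta\coloneqq\{v : \theta\in I_v\}\]
is a separator between $A$ and $B$ for each $\theta\in[0,1]$.

Build a maximal independent set $J$ greedily, considering the vertices in order of non-increasing length.
For each vertex $v$ there is then some $u\in J\cap N[v]$ with $\ell(u)\geq\ell(v)$.
It follows that $I_v\subseteq I'_u$, where $I_u'$ is the closed interval with the same center as $I_u$ and three times its length.
The intervals $I'_u$ with $u\in J$ have total length less than $3r\kappa$, so some $\theta\in[0,1]$ lies in fewer than $3r\kappa$ of them.
Thus $S_\theta$ is contained in the union of fewer than $3r\kappa$ closed neighborhoods, and $\alpha(S_\theta)<3dr\kappa$ by \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:menger}]
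Let $r$ be given by Theorem~\ref{thm:cover}, let $C$ and $D$ be given by Theorem~\ref{thm:round}, and let $c_\Delta$ be given by Theorem~\ref{thm:bddmenger} for $\Delta\coloneqq rD$.
Put $\mu\coloneqq 6drCc_\Delta$ and $\kappa\coloneqq 2Cc_\Delta k$, and let $\cX$ be an $r$-cover of $G$.

Suppose that no separator $S$ between $A$ and $B$ satisfies $\alpha(S)<\mu k=3dr\kappa$.
By Lemma~\ref{lem:fractional} and Theorem~\ref{thm:round}, there is a set $U$ that meets each member of $\cX$ in at most $D$ vertices, such that $G[U]$ contains $2c_\Delta k$ pairwise disjoint $A$-$B$ paths.
Each closed neighborhood is contained in the union of at most $r$ members of $\cX$, so $G[U]$ has maximum degree at most $\Delta$.
By Theorem~\ref{thm:bddmenger}, there are $k$ pairwise non-adjacent $A$-$B$ paths in $G[U]$, and they are also pairwise non-adjacent in $G$.
\end{proof}

\section{Finding a grid}\label{sec:grid}

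At this point, Conjecture~\ref{conj:grid} already follows from Theorem~\ref{thm:menger} and the reduction of Hickingbotham and Joret \cite{HJ}.
We give a different reduction, which loses only polylogarithmic factors.
It yields the following strengthening of Theorem~\ref{thm:subcubic}.

\begin{theorem}\label{thm:sparsify}
For every $d\geq 2$ there are constants $c$ and $w_0$ such that every $K_{1,d}$-free graph $G$ with $\atw(G)\geq w\geq w_0$ has a sparsifiable induced subgraph of treewidth at least $w/\log^cw$.
\end{theorem}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ and $w_0$ be given by Theorem~\ref{thm:sparsify}.
Since $g$ is bounded by a polynomial \cite{CT}, there is a constant $c'$ such that for every $k\geq 1$, the number $w\coloneqq g(k+2)\log^{c'}(k+2)$ satisfies $w\geq w_0$ and $w/\log^cw\geq g(k+2)$.
If $\atw(G)>w$, then $G$ has a sparsifiable induced subgraph of treewidth at least $g(k+2)$.
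This subgraph has the $((k+2)\times(k+2))$-grid as a minor.
By Theorem~\ref{thm:sparsifiable}, it has the $(k\times k)$-grid as an induced minor.
\end{proof}

\begin{observation}\label{obs:lower}
There is a constant $c$ such that for all sufficiently large $k$, some $K_{1,4}$-free graph $G$ without the $(k\times k)$-grid as a minor satisfies $\atw(G)\geq g(k)/\log^ck$.
\end{observation}

\begin{proof}
Apply Theorem~\ref{thm:cc} to a graph of treewidth $g(k)-1$ without the $(k\times k)$-grid as a minor.
The resulting subgraph $G$ has maximum degree at most $3$.
Hence it is $K_{1,4}$-free, and $\alpha(X)\geq|X|/4$ for all $X\subseteq V(G)$, which gives $\atw(G)\geq\tw(G)/4$.
\end{proof}

The proof of Theorem~\ref{thm:sparsify} has three steps.
We find a highly connected independent set, link it to itself in logarithmically many rounds, and then reduce the maximum degree to a constant.

Call an independent set $I$ of $G$ \emph{linked} if every separation $(V_1,S,V_2)$ of $G$ satisfies
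\[\min\{|I\cap V_1|,|I\cap V_2|\}\leq\alpha(S).\]
The next lemma follows the classical recursive construction of tree-decompositions, which was adapted to the tree-independence number in \cite{DFGKM}.

\begin{lemma}\label{lem:linked}
Let $w$ be a positive integer.
Every graph $G$ with $\atw(G)>2w$ has a linked independent set of size $w$.
\end{lemma}

\begin{proof}
Suppose that there is no such set.
We show by induction on $|Z|$ that for all $W\subseteq Z\subseteq V(G)$ with $\alpha(W)\leq w$, the graph $G[Z]$ has a tree-decomposition whose bags have independence number at most $2w$ and in which some bag contains $W$.

If $\alpha(Z)\leq w$, then one bag suffices.
Otherwise, enlarge $W$ within $Z$ until $\alpha(W)=w$, and let $I\subseteq W$ be an independent set of size $w$.
There is a separation $(V_1,S,V_2)$ of $G$ with $|I\cap V_j|>\alpha(S)$ for both $j\in[2]$.
Put $Z_j\coloneqq Z\cap(V_j\cup S)$ and $W_j\coloneqq(W\cap V_j)\cup(Z\cap S)$.
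Then $Z_j\neq Z$.
Since $\alpha(W\cap V_j)+|I\cap V_{3-j}|\leq\alpha(W)=w$, we also have $\alpha(W_j)\leq w$.
Apply the induction hypothesis to $W_j\subseteq Z_j$ for both $j$, and join the two bags containing $W_1$ and $W_2$ to a new bag $W\cup(Z\cap S)$.
This gives the required decomposition, as $\alpha(S)<w$.
The case $Z=V(G)$ contradicts $\atw(G)>2w$.
\end{proof}

If $I$ is linked and $A,B\subseteq I$, then every separator $S$ between $A$ and $B$ satisfies
\begin{equation}\label{eq:linked}
\alpha(S)\geq\tfrac12\min\{|A|,|B|\}.
\end{equation}
To see this, let $V_1$ be the union of the components of $G-S$ that meet $A$, and let $V_2\coloneqq V(G)\setminus(V_1\cup S)$.
As $|I\cap S|\leq\alpha(S)$, we have $|I\cap V_1|\geq|A|-\alpha(S)$ and $|I\cap V_2|\geq|B|-\alpha(S)$, and \eqref{eq:linked} follows.

The second step is a variant of the cut-matching game of Khandekar, Rao, and Vazirani \cite{KRV}, which is also used in \cite{CC}.
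We analyze it with the entropy potential of Khandekar, Khot, Orecchia, and Vishnoi \cite{KKOV}.

\begin{lemma}\label{lem:logdegree}
Let $d\geq 2$ and let $w$ be a sufficiently large integer in terms of $d$.
Every $K_{1,d}$-free graph $G$ with $\atw(G)>2w$ has an induced subgraph of maximum degree at most $\log^2w$ and treewidth at least $w/\log^2w$.
\end{lemma}

\begin{proof}
Let $I$ be a linked independent set of size $w$, and let $\mu$ be given by Theorem~\ref{thm:menger}.
Put
\[q\coloneqq\Big\lfloor\frac{w}{8\mu}\Big\rfloor\geq\frac{w}{16\mu},\qquad T\coloneqq\lceil 48\mu\log w\rceil,\qquad \sigma\coloneqq\frac{w}{100T}.\]
We maintain a set $U\supseteq I$ and, for each $u\in I$, a probability distribution $p_u$ on $I$.
Initially $U=I$ and $p_u$ is concentrated on $u$.
In each round we choose $q$ pairwise non-adjacent induced paths of $G$, each with two distinct ends in $I$, and add their vertices to $U$.
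For each of these paths, with ends $a$ and $b$, we replace both $p_a$ and $p_b$ by $(p_a+p_b)/2$.
Let $\Phi\coloneqq\sum_{u\in I}\mathsf{H}(p_u)$, where $\mathsf{H}$ denotes entropy.
We always have $0\leq\Phi\leq w\log w$.

\begin{claim}\label{clm:round}
If fewer than $T$ rounds have been performed and $\tw(G[U])+1\leq\sigma$, then there is a further round that increases $\Phi$ by more than $w/(48\mu)$.
\end{claim}

Take a separation $(V_1,S,V_2)$ of $G[U]$ with $|S|\leq\sigma$ and $|I\cap V_j|\leq 2w/3$ for $j\in[2]$.
Let $I_1\coloneqq I\cap V_1$ and $I_2\coloneqq I\setminus I_1$.
Both sets have size at least $w/3-\sigma$.
Every path of $G[U]$ from $I_1$ to $I_2$ meets $S$, so each earlier round used at most $\sigma$ paths with one end in $I_1$ and the other in $I_2$.

Follow the quantity
\[\sum_{u\in I_1}p_u(I_2)+\sum_{u\in I_2}p_u(I_1)\]
through the earlier rounds.
It starts at $0$.
Averaging two distributions on the same side does not change it, and averaging two on opposite sides increases it by at most $1$.
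Hence it is now at most $T\sigma=w/100$.
So at most $w/25$ vertices $u$ have more than $1/4$ of the mass of $p_u$ on the opposite side.
Let $A\subseteq I_1$ and $B\subseteq I_2$ consist of all other vertices.
Then $|A|,|B|\geq w/3-w/100-w/25\geq w/4$.
By \eqref{eq:linked} and Theorem~\ref{thm:menger}, there are $q$ pairwise non-adjacent $A$-$B$ paths in $G$.
We may take them to be induced, and we use them for the next round.

Let $a\in A$ and $b\in B$ be the ends of one of these paths.
Draw a sample from $p_a$ or from $p_b$ according to a fair coin.
The mutual information between the coin and the sample is
\[\mathsf{H}\Big(\frac{p_a+p_b}{2}\Big)-\frac{\mathsf{H}(p_a)+\mathsf{H}(p_b)}{2}.\]
The side that contains the sample predicts the coin with error probability at most $1/4$.
By Fano's inequality, the mutual information is therefore at least $1-\mathsf{H}(1/4,3/4)>1/6$.
Thus each path increases $\Phi$ by more than $1/3$, and $q/3\geq w/(48\mu)$.
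This proves the claim.
\medskip

Since $T$ rounds as in Claim~\ref{clm:round} would give $\Phi>w\log w$, we reach $\tw(G[U])>\sigma-1$ after fewer than $T$ rounds.
The paths of one round induce a bipartite graph, so $U$ is a union of at most $2T$ independent sets.
By \eqref{eq:star}, the maximum degree of $G[U]$ is at most $2Td$.
For large $w$ we have $2Td\leq\log^2w$ and $\sigma-1\geq w/\log^2w$.
\end{proof}

The third step uses Korhonen's technique of contracting and uncontracting \cite{Kor}; see also \cite{BHKM}.
The cover lets us finish after a number of rounds that does not depend on the maximum degree.

\begin{lemma}\label{lem:constantdegree}
For every $r$ there is a constant $c$ such that the following holds for all sufficiently large $w$.
If $G$ has an $r$-cover, maximum degree at most $\log^2w$, and treewidth at least $w/\log^2w$, then $G$ has an induced subgraph of maximum degree at most $4r^4$ and treewidth at least $w/\log^cw$.
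\end{lemma}

\begin{proof}
Fix an $r$-cover $\cX$ and a linear order of its members.
For $X\in\cX$ and $i\in[r]$, let $X^i$ be the set of vertices $v$ for which $X$ is the $i$-th member containing $v$.
Then $X=X^1\cup\dots\cup X^r$, and for fixed $i$ the sets $X^i$ are pairwise disjoint.

Let $\delta$ be given by Theorem~\ref{thm:cc}, and put $c_i\coloneqq 2+i(3+\delta)$.
Starting with $G_0\coloneqq G$, we construct for each $i\in[r]$ an induced subgraph $G_i$ of $G_{i-1}$ such that
\[\tw(G_i)\geq w/\log^{c_i}w\qquad\text{and}\qquad|X^i\cap V(G_i)|\leq 4r^2\quad\text{for all }X\in\cX.\]

A \emph{cell} is a component of $G[X^i\cap V(G_{i-1})]$ for some $X\in\cX$.
The cells are pairwise disjoint, and each $X$ gives rise to at most $r$ of them.
Each cell has independence number at most $r$, and hence at most $r(\log^2w+1)$ vertices.
Let $F$ be obtained from $G_{i-1}$ by contracting each cell to a vertex.
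Replacing contracted vertices by their cells in a tree-decomposition of $F$ shows that
\[\tw(G_{i-1})+1\leq r(\log^2w+1)(\tw(F)+1).\]
For large $w$, Theorem~\ref{thm:cc} thus gives a subgraph $F'$ of $F$ with maximum degree at most $3$ and treewidth at least $w/\log^{c_i}w$.

For each edge of $F'$, select a corresponding edge of $G_{i-1}$.
Each cell contains at most three ends of selected edges, and these can be connected by at most two induced paths inside the cell.
Each such path has at most $2r$ vertices.
So each cell has a connected subset of size at most $4r$ that contains all its ends of selected edges.
Let $G_i$ be obtained from $G_{i-1}$ by deleting the remaining vertices of each cell.
Then $F'$ is a minor of $G_i$, and $G_i$ has both required properties.

Finally, $G_r$ contains at most $4r^3$ vertices of each member of $\cX$, so its maximum degree is at most $4r^4$.
\end{proof}

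\begin{proof}[Proof of Theorems~\ref{thm:sparsify} and~\ref{thm:subcubic}]
Let $w$ be sufficiently large, and apply Lemma~\ref{lem:logdegree} with $\lceil w/2\rceil-1$ in place of $w$.
The resulting induced subgraph is $K_{1,d}$-free, so by Theorem~\ref{thm:cover} it has an $r$-cover, where $r$ depends only on $d$.
Apply Lemma~\ref{lem:constantdegree} to it, and then the first part of Theorem~\ref{thm:sparsifiable} with $\Delta=4r^4$.
Each step loses a factor $\log^{\mathcal{O}_d(1)}w$, so we obtain a sparsifiable induced subgraph of $G$ of treewidth at least $w/\log^{\mathcal{O}_d(1)}w$.
Its maximum degree is at most $3$ by definition.
\end{proof}

\section{Consequences}\label{sec:apps}

\subsection{Excluding a planar graph}

Every planar graph on $n$ vertices is an induced minor of the $(28n\times 28n)$-grid \cite[Theorem~12]{CDD}.
Together with Theorem~\ref{thm:main} and the bound on $g$ from \cite{CT}, this gives the following.

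\begin{corollary}\label{cor:planar}
Let $d\geq 2$ and let $H$ be a planar graph on $n$ vertices.
Every $K_{1,d}$-free graph without $H$ as an induced minor has tree-independence number $\mathcal{O}_d(n^{10})$.
\end{corollary}

This includes the ladder theorems of \cite{CW}, and settles the conjectures made there on the double ladder and the double wheel, both of which are planar.

A class is \emph{$(\tw,\omega)$-bounded} if the treewidth of all induced subgraphs of its members is bounded by a function of their clique number.

\begin{corollary}\label{cor:equivalent}
For a class $\mathcal{G}$ of $K_{1,d}$-free graphs that is closed under taking induced subgraphs, the following are equivalent.
\begin{enumerate}
    \item $\mathcal{G}$ has bounded tree-independence number.
    \item Some planar graph is an induced minor of no member of $\mathcal{G}$.
    \item $\mathcal{G}$ is $(\tw,\omega)$-bounded.
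    \item The members of $\mathcal{G}$ of maximum degree at most $3$ have bounded treewidth.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement implies the second, because $\atw$ does not increase when taking induced minors \cite{DMS} and is unbounded on grids.
The converse is Corollary~\ref{cor:planar}.
The first statement implies the third by Ramsey's Theorem, the third implies the fourth, and the fourth implies the first by Theorem~\ref{thm:subcubic}.
\end{proof}

\textsc{Maximum Weight Independent Set} is solvable in polynomial time on every class of bounded tree-independence number \cite{Yol,DMS,DFGKM}.
By Corollary~\ref{cor:planar}, this applies to $K_{1,d}$-free graphs without a fixed planar graph as an induced minor.
The star cannot be omitted unless $\mathsf{P}=\mathsf{NP}$, since Bonnet and Chang \cite{BC} showed that the problem is $\mathsf{NP}$-hard on graphs without the $(5\times 5)$-grid as an induced minor.

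\subsection{Packing non-adjacent planar induced minors}

Choi and Wiederrecht \cite{CW} introduced the independence Erd\H{o}s-P\'osa property and proved it for the connected induced subgraphs of ladders with subdivided rungs.
Their argument now applies to all connected planar graphs.

\begin{corollary}\label{cor:ep}
Let $H$ be a connected planar graph and let $d\geq 2$.
For every positive integer $k$ and every $K_{1,d}$-free graph $G$, either $G$ has $k$ pairwise non-adjacent induced subgraphs that each have $H$ as an induced minor, or there is a set $X\subseteq V(G)$ with $\alpha(X)\in\mathcal{O}_{d,H}(k^{11})$ such that $H$ is not an induced minor of $G-X$.
\end{corollary}

\begin{proof}
Suppose that the first outcome fails.
Then $G$ excludes the disjoint union of $k$ copies of $H$ as an induced minor.
By Corollary~\ref{cor:planar}, it has a tree-decomposition whose bags have independence number $\mathcal{O}_{d,H}(k^{10})$.
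To each connected induced subgraph of $G$ with $H$ as an induced minor, associate the subtree formed by the nodes whose bags meet it.
Disjoint subtrees correspond to non-adjacent subgraphs, so no $k$ of these subtrees are pairwise disjoint.
For subtrees of a tree, the packing number equals the hitting number, so some set of at most $k-1$ nodes meets all of them.
Let $X$ be the union of the bags of these nodes.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorems~\ref{thm:main} and~\ref{thm:menger} determine the dependence on $k$ up to a polylogarithmic and a constant factor, respectively, the former in terms of the function $g$.
The dependence on $d$ is another matter.
Our proof of Theorem~\ref{thm:cover} applies Ramsey's Theorem $d$ times, and each of Theorems~\ref{thm:round} and~\ref{thm:bddmenger} adds an exponential.
We do not know whether $r$ in Theorem~\ref{thm:cover} or $\mu$ in Theorem~\ref{thm:menger} can be polynomial in $d$.
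We also do not know whether the exponent $c$ in Theorem~\ref{thm:main} can be independent of $d$.

Our methods do not extend to graphs with large induced stars, as these have no $r$-cover with bounded $r$.
In that setting, the natural replacement for a separator of small independence number is one that is dominated by few vertices.
We leave open whether the absence of $k$ pairwise non-adjacent $A$-$B$ paths always forces such a separator.

\end{document}
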